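# Mishchenko–Fomenko Theory and Polarizations of Arbitrary Adjoint Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex semisimple Lie algebra and let $\Phi$ be the Mishchenko–Fomenko map obtained by translating the invariants in a direction $y\in\mathfrak g$. For regular semisimple $y$, Kostant showed that $\Phi$ polarizes a dense open subset of each regular adjoint orbit, with fibers that may be disconnected.

We prove that for every regular $y$ and every adjoint orbit $O$, every nonempty fiber of $\Phi|O$ is Lagrangian. The image $\Phi(O)$ is closed, and $\overline O$ is finite over a trivial vector bundle on $\Phi(O)$. The hypothesis on $y$ is necessary. No classification is used, and a case-free proof of Elashvili's conjecture results. An example shows that Kostant's Hessenberg section has no analogue for general orbits.

In Kostant's setting we also determine the components of every fiber. They correspond to the weights of the representation of highest weight $\rho^\vee$ of the dual Lie algebra, taken in the coinvariants of a monodromy group.

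**Keywords**: adjoint orbits, polarizations, Poisson commutative subalgebras, index of centralizers

**MSC classification codes**: 53D12, 53D17, 17B08, 17B63, 14H70

## 0. Introduction

**0.1.** Let $\mathfrak g=\mathfrak n_-+\mathfrak h+\mathfrak n$ be a complex semisimple Lie algebra of rank $\ell$, with adjoint group $G$ and Killing form $(\,,\,)$. Put $\mathfrak b=\mathfrak h+\mathfrak n$, $\mathfrak b_-=\mathfrak h+\mathfrak n_-$, $n=\dim\mathfrak n$ and $b=n+\ell$. Each adjoint orbit $O$ carries the symplectic form
$$\omega_O([u,x],[v,x])=(x,[u,v]).$$
A subvariety of $O$ is *isotropic* if $\omega_O$ vanishes on its smooth locus. It is *Lagrangian* if, in addition, all its components have dimension $\frac12\dim O$.

Let $\chi=(I_1,\dots,I_\ell):\mathfrak g\to\mathbb C^\ell$ be given by homogeneous generators of $S(\mathfrak g)^G$. Their degrees $d_j$ add up to $b$. Fix $y\in\mathfrak g$ and write
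$$I_j(x+ty)=I_j(y)\,t^{d_j}+\sum_{k=0}^{d_j-1}q_{jk}(x)\,t^k .$$
By [MF] the $q_{jk}$ generate a Poisson commutative algebra $\mathcal H_y$. Put
$$\Phi=(q_{jk}):\mathfrak g\to\mathbb C^b,\qquad X_c=\Phi^{-1}(c).$$
We regard $c\in\mathbb C^b$ as a polynomial map $\mathbb C\to\mathbb C^\ell$, so that $x\in X_c$ if and only if $\chi(x+ty)=c(t)$ for all $t$. Let $\mathfrak g^{\rm sreg}$ be the set where $\Phi$ is a submersion, and put $F_c=X_c\cap\mathfrak g^{\rm sreg}$.

Let $e$ be a sum of simple root vectors, one for each simple root, and put ${\rm Hess}=e+\mathfrak b_-$. The main result of [K2], Theorem 4.14, assumes that $y\in\mathfrak h$ is regular and that $O$ is a regular orbit. It says that the $F_c$ contained in $O$ polarize $O\cap\mathfrak g^{\rm sreg}$, and that $O\cap{\rm Hess}$ is a Lagrangian cross-section.

**0.2.** One calls $\mathcal H_y$ *complete* on $O$ if $\Phi|O$ has generic rank $\frac12\dim O$. For arbitrary regular $y$, completeness was proved on regular orbits by Crooks, Rosemann and Röser [CRR], and on regular and semisimple orbits by Panyushev and Yakimova [PY].

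In [PY] completeness on all orbits is obtained for $y$ in an unspecified dense open set. That result rests on a criterion of Bolsinov [Bo] and on Elashvili's conjecture, which was verified in [Y], [dG], [CM2] using the classification and computer calculations. The difficulty of treating all regular $y$ is pointed out in [PY, §2].

As for special fibers, Moreau [Mo], using [CM1], showed that $X_c$ has pure dimension $n$ when $y$ is regular.

**0.3.** Our main theorem covers all regular $y$, all orbits and all fibers.

**Theorem 0.1.** *Let $y$ be regular and let $O$ be any adjoint orbit. Put $\dim O=2m$.*

*(a) One has $\Phi(O)=\Phi(\overline O)$, and this is a closed irreducible $m$-dimensional subvariety of $\mathbb C^b$.*

*(b) For every $c\in\Phi(O)$ the fiber $O\cap X_c$ is Lagrangian in $O$ and dense in $\overline O\cap X_c$.*

*(c) The set $O^\circ$ where $\Phi|O$ has rank $m$ is Zariski open and dense in $O$, and the fibers of $\Phi|O^\circ$ define a polarization of $O^\circ$. In particular $\mathcal H_y$ is complete on $O$.*

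*(d) There is a linear map $\pi:\mathfrak g\to\mathbb C^m$ such that $(\Phi,\pi):\overline O\to\Phi(O)\times\mathbb C^m$ is finite and surjective.*

*If $y$ is not regular, then (b) fails for every regular semisimple orbit.*

For regular $O$ one has $O^\circ=O\cap\mathfrak g^{\rm sreg}$, so (c) contains Kostant's polarization. Elashvili's conjecture is not used in the proof, and we deduce it in §2.3. The remaining feature of Kostant's theorem, the cross-section, does not extend.

**Theorem 0.2.** *Let $O\subset\mathfrak{so}_{10}$ be the nilpotent orbit of Jordan type $(3,3,2,2)$. For no regular $y$ does $\Phi:O\to\Phi(O)$ have a continuous section.*

**0.4.** Now let $y\in\mathfrak h$ be regular. It is shown in [K2] that $F_c$ is a finite union of leaves of the polarization. We determine these leaves.

Let $T\subset G$ be the torus with Lie algebra $\mathfrak h$, let $W$ be the Weyl group, and let $\Lambda={\rm Hom}(\mathbb C^\times,T)$ be the coweight lattice. Let $\Delta\supset\Delta_+$ be the roots and positive roots, and put
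$$\rho^\vee=\tfrac12\sum_{\alpha\in\Delta_+}\alpha^\vee,\qquad \Psi=\Big\{\tfrac12\sum_{\alpha\in\Delta_+}\pm\alpha^\vee\Big\}\subset\Lambda .$$
By Weyl's character formula, $\Psi$ is the set of weights of the irreducible representation of highest weight $\rho^\vee$ of the dual Lie algebra.

Let $\Sigma_c$ be the finite set of $t\in\mathbb C$ for which $c(t)$ is not the value of $\chi$ at a regular semisimple element. For large $|t|$ there is a unique holomorphic $\lambda_c(t)\in\mathfrak h$ with $\chi(\lambda_c(t))=c(t)$ and $\lambda_c(t)/t\to y$. Let $W_c$ be the group of $w\in W$ such that $w\lambda_c$ is an analytic continuation of $\lambda_c$ in $\mathbb C\setminus\Sigma_c$. Put
$$\Lambda_c=\Lambda\Big/\sum_{w\in W_c}(1-w)\Lambda .$$

**Theorem 0.3.** *Let $y\in\mathfrak h$ be regular and let $c\in\mathbb C^b$ be arbitrary. The scheme $X_c$ is reduced and $F_c$ is dense in it. The connected components of $F_c$, equivalently the irreducible components of $X_c$, are in natural bijection with the image of $\Psi$ in $\Lambda_c$. The component meeting ${\rm Hess}$ corresponds to $\rho^\vee$.*

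In particular $X_0$ has exactly $|\Psi|$ components. Crooks and Röser [CR] gave a recursion for this number, which involves the undetermined number of what they call exotic components. For $\mathfrak{gl}_N$ and nodal spectral curves, a description of the fibers by graphical zonotopes is given by Izosimov [I]. We do not count components for nonsemisimple $y$ or for nonregular orbits.

**0.5.** Proving isotropy by reduction to a Borel subgroup is an idea from Ginzburg's treatment of the global nilpotent cone [Gi]. Related results for Hitchin systems are in [BKV] and [LL]. The torsors under regular centralizers in §3, and the role of coinvariants, come from Donagi–Gaitsgory [DG] and Ngô [N]. The local model in §4 is that of a nondegenerate singular point of rank zero; compare [BO].

## 1. Isospectral elements and the symplectic form

**1.1.** We use the following known facts. The first two hold over any algebraically closed field containing $\mathbb C$.

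**(A)** ([K1]) Each fiber of $\chi$ is a finite union of orbits, exactly one of which is regular. The gradients $dI_j(x)$ lie in $\mathfrak g^x$, and they are independent if and only if $x$ is regular. For regular $x$ the group $G^x$ is connected and abelian.

**(B)** (Grothendieck's simultaneous resolution over the regular set; see [DG], [N, §2.4]) Let $B$ be the Borel subgroup with Lie algebra $\mathfrak b$. If $z$ is regular and $\lambda\in\mathfrak h$ satisfies $\chi(\lambda)=\chi(z)$, then there is a unique $gB\in G/B$ with $g^{-1}\cdot z\in\lambda+\mathfrak n$. It depends algebraically on $(z,\lambda)$.

**(C)** ([Bo]; see also [CR]) For regular $y$, one has $x\in\mathfrak g^{\rm sreg}$ if and only if $x+ty$ is regular for all $t\in\mathbb C$.

**(D)** ([T]; [K2, Theorem 4.1]) For regular $y\in\mathfrak h$, the map $\Phi:{\rm Hess}\to\mathbb C^b$ is an isomorphism. We denote its inverse by $\sigma$, so that $\sigma(c)\in F_c$.

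**1.2.** Let $F\supset\mathbb C$ be a field with two $\mathbb C$-linear derivations $\delta_1,\delta_2$. They extend uniquely to the algebraic closure $\overline F$. The elements of $\overline F$ killed by both form an algebraically closed field $F_0$, the field of constants. The $\delta_i$ act on $\mathfrak g(F)=\mathfrak g\otimes F$. We call $\gamma\in\mathfrak g(F)$ *isospectral* if $\chi(\gamma)$ is constant.

For such $\gamma$, the fiber of $\chi$ through $\gamma$ is defined over $F_0$. By (A) it is the union of the orbits of finitely many points of $\mathfrak b(F_0)$. Hence
$$\gamma=g\cdot\gamma_0,\qquad g\in G(\overline F),\quad\gamma_0\in\mathfrak b(F_0).\tag{1.1}$$
The linear equations $\delta_i\gamma=[u_i,\gamma]$ therefore have the solutions $u_i=(\delta_ig)g^{-1}$ over $\overline F$, and so they have solutions over $F$. Put
$$\Omega(\gamma)=(\gamma,[u_1,u_2])\in F.\tag{1.2}$$
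This does not depend on the choice of the $u_i$, and it is unchanged when $F$ and its derivations are extended.

Let $\beta$ be isospectral, with $\delta_i\beta=[u_i,\beta]$. Let $k\in G(F)$ and put $v_i=k^{-1}\delta_ik\in\mathfrak g(F)$. Then $\delta_i(k\cdot\beta)=k\cdot[u_i+v_i,\beta]$. Expanding $(\beta,[u_1+v_1,u_2+v_2])$ gives
$$\Omega(k\cdot\beta)=\Omega(\beta)+(\beta,[v_1,v_2])+(\delta_2\beta,v_1)-(\delta_1\beta,v_2).\tag{1.3}$$

The next statement is a form of [CG, Theorem 3.3.7].

**Proposition 1.1.** *If $\beta\in\mathfrak b(F)$ is isospectral, then $\Omega(\beta)=0$.*

**Proof.** We may assume $F=\overline F$. Since $\chi|\mathfrak h$ is finite, the $\mathfrak h$-component of $\beta$ is constant, so $\delta_i\beta\in\mathfrak n(F)$. As $(\mathfrak b,\mathfrak n)=0$, formula (1.3) shows that $\Omega$ is $B(F)$-invariant on isospectral elements of $\mathfrak b(F)$.

Write $\beta=g\cdot\gamma_0$ as in (1.1). By the Bruhat decomposition, $g=b_1wb_2$ with $b_i\in B(F)$ and $w\in G(\mathbb C)$. Both $b_2\cdot\gamma_0$ and $wb_2\cdot\gamma_0=b_1^{-1}\cdot\beta$ lie in $\mathfrak b(F)$, and $w$ is constant. Therefore
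$$\Omega(\beta)=\Omega(wb_2\cdot\gamma_0)=\Omega(b_2\cdot\gamma_0)=\Omega(\gamma_0)=0.$$
QED

**1.3.** The $u_i$ in (1.2) may have poles where $\gamma$ passes into a smaller orbit. The next proposition shows that $\Omega(\gamma)$ does not.

**Proposition 1.2.** *Let $A\supset\mathbb C$ be a discrete valuation ring with fraction field $F$, stable under $\delta_1,\delta_2$. Let $\gamma\in\mathfrak g(A)$ be isospectral and lie in a Borel subalgebra defined over $F$. Then $\Omega(\gamma)\in A$.*

*If the maximal ideal is also stable under the $\delta_i$, then the residue of $\Omega(\gamma)$ is $\Omega(\bar\gamma)$, where $\bar\gamma$ is the residue of $\gamma$.*

**Proof.** Since $G/B$ is projective, the given point of $(G/B)(F)$ lies in $(G/B)(A)$. It lifts to $k\in G(A)$ because $G\to G/B$ is Zariski locally trivial. Thus $\gamma=k\cdot\beta$ with $\beta\in\mathfrak b(A)$. By (1.3) and Proposition 1.1,
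$$\Omega(\gamma)=(\beta,[v_1,v_2])+(\delta_2\beta,v_1)-(\delta_1\beta,v_2),\qquad v_i\in\mathfrak g(A).$$
This lies in $A$. If the derivations descend to the residue field, the same formula holds for $\bar\gamma=\bar k\cdot\bar\beta$, which gives the second statement. QED

## 2. The Lagrangian fibration of an arbitrary orbit

**2.1.** We apply §1 to the pencil $x+ty$.

**Theorem 2.1.** *Let $y$ be regular. Then $O\cap X_c$ is isotropic in $O$ for every orbit $O$ and every $c\in\mathbb C^b$.*

**Proof.** Let $Z$ be an irreducible component of $O\cap X_c$. Let $x\in\mathfrak g(\mathbb C(Z))$ be the point given by the inclusion $Z\subset\mathfrak g$. Two rational vector fields $\delta_1,\delta_2$ on $Z$ are derivations of $\mathbb C(Z)$, and $\omega_O(\delta_1,\delta_2)=\Omega(x)$. We must show that this vanishes.

Let $K$ be the algebraic closure of $\mathbb C(Z)$, and extend the $\delta_i$ to $K(t)$ by $\delta_it=0$. The element $\gamma=x+ty$ is isospectral, since $\chi(\gamma)=c(t)$. Put $s=1/t$. Then $s\gamma=y+sx$ is regular at $s=0$, so $\gamma$ is a regular element of $\mathfrak g(K(t))$. Put
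$$r=\Omega(\gamma)\in K(t).$$

We first show that $r$ is a polynomial with $r(0)=\Omega(x)$. Choose a smooth connected affine complex curve $\Gamma$, a finite morphism $t:\Gamma\to\mathbb C$ and a morphism $\lambda:\Gamma\to\mathfrak h$ with $\chi(\lambda)=c(t)$. For instance, normalize a component of $\mathbb C\times_{\mathbb C^\ell}\mathfrak h$. Let $F$ be the fraction field of the Dedekind domain $R=K\otimes\mathbb C[\Gamma]$.

The derivations $\delta_i\otimes1$ preserve $R$ and all its localizations. The Borel subalgebra attached to $(\gamma,\lambda)$ by (B) is unique, hence Galois invariant, hence defined over $F$. So Proposition 1.2 applies at every maximal ideal of $R$, including those lying over values $t\in K\setminus\mathbb C$. It gives $r\in R$. Since $R$ is integral over $K[t]$, we get $r\in K[t]$.

Take a complex point of $\Gamma$ over $t=0$. The corresponding maximal ideal of $R$ is stable under the $\delta_i$, its residue field is $K$, and the residue of $\gamma$ is $x$. By Proposition 1.2, $r(0)=\Omega(x)$.

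Next we show that $r$ vanishes at infinity. Let $A$ be the localization of $K[s]$ at $s=0$. The endomorphism ${\rm ad}(y+sx)$ of $\mathfrak g(A)$ has rank $2n$ over both the fraction field and the residue field, so its cokernel is torsion free. Over the fraction field its image contains $\delta_ix=\delta_i\gamma$. Hence
$$\delta_ix=[v_i,y+sx]=[sv_i,\gamma]\quad\text{with } v_i\in\mathfrak g(A).$$
It follows that $r=s\,(y+sx,[v_1,v_2])\in sA$.

Thus $r$ is a polynomial vanishing at infinity. So $r=0$, and $\Omega(x)=0$. QED

**2.2. Proof of Theorem 0.1.** The Hamiltonian vector fields of the $q_{jk}$ span an isotropic subspace of each $T_xO$. So $\Phi|O$ has rank at most $m$ everywhere, and the irreducible variety $Y=\overline{\Phi(O)}$ has dimension at most $m$.

Let $\mathfrak a\subset S(\mathfrak g)$ be the ideal of $\overline O$, and let ${\rm gr}\,\mathfrak a$ be its ideal of top degree forms. The zero set $C$ of ${\rm gr}\,\mathfrak a$ is a $G$-stable cone of dimension $2m$ on which the $I_j$ vanish. It is therefore a finite union of orbits of dimension at most $2m$. By Theorem 2.1, the cone $C\cap X_0$ has dimension at most $m$.

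Choose a linear map $\pi:\mathfrak g\to\mathbb C^m$ whose kernel meets $C\cap X_0$ only in $0$. The components of $\Phi$ and $\pi$ are homogeneous, so $S(\mathfrak g)/{\rm gr}\,\mathfrak a$ is a finite module over the algebra they generate. By induction on degree, so is $S(\mathfrak g)/\mathfrak a$.

Thus $(\Phi,\pi):\overline O\to Y\times\mathbb C^m$ is finite. Its image is closed of dimension $2m$. Hence it is surjective, $\dim Y=m$ and $\Phi(\overline O)=Y$.

For $c\in Y$, every component of $\overline O\cap X_c$ has dimension at least $2m-\dim Y=m$. The boundary $\overline O\setminus O$ is a finite union of orbits of dimension less than $2m$. By Theorem 2.1 it meets $X_c$ in dimension less than $m$. So $O\cap X_c$ is nonempty and dense in $\overline O\cap X_c$. Being isotropic, it is Lagrangian. This proves (a), (b) and (d).

The generic rank of $\Phi|O$ is $\dim Y=m$, so $O^\circ$ is open and dense. By the constant rank theorem, the fibers of $\Phi|O^\circ$ foliate $O^\circ$ by submanifolds, and these are Lagrangian by (b). This proves (c).

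Finally, suppose $y$ is not regular. By (A), the linear functions $q_{j,d_j-1}(x)=(dI_j(y),x)$ are dependent. So $\dim\Phi(\mathfrak g)<b$, and every nonempty $X_c$ has dimension greater than $n$. A regular semisimple orbit $O$ is a full fiber of $\chi$, so it contains each $X_c$ that it meets. Since $\dim O=2n$, these are not isotropic. QED

**2.3.** The index of a Lie algebra is the minimal dimension of a coadjoint stabilizer. The passage from completeness to the next statement is Bolsinov's [Bo]. We include it so that the case-free proof is complete.

**Corollary 2.2** (Elashvili's conjecture). *For every $x\in\mathfrak g$, the index of $\mathfrak g^x$ is $\ell$.*

**Proof.** For regular $y$ let
$$\mathfrak s_y=\{u\in\mathfrak g^x\mid [y,u]\in[x,\mathfrak g]\}.$$
This is the stabilizer of the linear form $(y,\cdot)$ on $\mathfrak g^x$. The kernel of ${\rm ad}(x+ty)$ on $\mathfrak g[[t]]$ is a direct summand of rank $\ell$. Its constant terms form an $\ell$-dimensional subspace $\mathfrak k_y\subset\mathfrak s_y$. Since regular elements are dense, the index is at least $\ell$.

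By Theorem 0.1(c), after conjugating $y$ we may assume that $x\in O^\circ$, where $O=G\cdot x$. Let $D$ be the span of the $dI_j(x+ty)$ for $t\ne0$, which is also the span of the $dq_{jk}(x)$. Then $D+\mathfrak g^x$ is maximal isotropic for the form $(x,[\cdot,\cdot])$. Also $[y,D]=[x,D]$ by (A).

Let $u_0\in\mathfrak s_y$ and choose $u_1$ with $[x,u_1]+[y,u_0]=0$. For $v\in D$,
$$(x,[u_1,v])=(u_0,[y,v])\in(u_0,[x,\mathfrak g])=0.$$
So $u_1\in D+\mathfrak g^x$, and we may take $u_1\in D$. Now choose successively $u_{k+1}\in D$ with $[x,u_{k+1}]+[y,u_k]=0$. Then $\sum u_kt^k$ commutes with $x+ty$, so $u_0\in\mathfrak k_y$. Hence $\dim\mathfrak s_y=\ell$. QED

**2.4.** The following example was suggested by the singular Hitchin bases of type $D$ found in [BK].

**Proof of Theorem 0.2.** Let $S$ be the symmetric form on $V=\mathbb C^{10}$, and fix a compatible volume form. For $x\in O$, the kernel $K$ of $x$ is an isotropic $4$-plane. Consider the skew forms
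$$X=S(\cdot,x\,\cdot),\qquad Y=S(\cdot,y\,\cdot).$$
Let $X'$ be the nondegenerate form induced by $X$ on $V/K$. Define a skew form on $K$ by $\Theta(k,k')=S(k,v)$, where $xv=k'$. It has rank $2$ and kernel ${\rm im}\,x^2$.

Use a basis of volume $1$ whose last four vectors span $K$, and write
$${\rm Pf}(X')\,{\rm Pf}(tY|_K-z^2\Theta)=p(x)\,t^2+r(x)\,z^2t .$$
The functions $p$ and $r$ do not depend on the basis, and they are regular on $O$.

Give $z$ weight $1$ and $t$ weight $2$. In the matrix $X+tY-zS$, the Schur complement of the upper left $6\times6$ block is $tY|_K-z^2\Theta$ plus terms of weight at least $3$. So the weight $8$ part of $\det(z-x-ty)$ is $(pt^2+rz^2t)^2$. Also, $p$ is the coefficient of $t^2$ in ${\rm Pf}(X+tY)$. Hence $p$ and $pr$ are polynomials in $\Phi$.

Since $y$ is regular, $Y\wedge Y\neq0$. Since $\bigwedge^4V$ is irreducible, it follows that $p$ is not identically zero on $O$. Suppose $\tau$ is a continuous section. Then $r=r\circ\tau\circ\Phi$ wherever $p\ne0$, and hence on all of $O$. By Theorem 0.1(a), this formula extends $r$ continuously to $\overline O$.

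Write $x=x_1+x_2$ according to an orthogonal decomposition $V=V_1\oplus V_2$, with $x_1$ of type $(3,3)$ and $x_2$ of type $(2,2)$. Take the last four basis vectors so that $k_1,k_2$ span $K\cap V_1$ and $k_3,k_4$ span $K\cap V_2$. Then
$$r(x)=-{\rm Pf}(X')\,Y(k_1,k_2)\,\Theta(k_3,k_4).$$
Since $\bigwedge^2V$ is irreducible, we can choose $x\in O$ with $r(x)\ne0$.

Replacing $x_2$ by $\epsilon x_2$ multiplies the first factor by $\epsilon$ and the last by $\epsilon^{-1}$. Let $x_2'$ be the conjugate of $x_2$ by a reflection of $V_2$. Transporting the basis by this reflection preserves the three factors and reverses the volume. So for $\epsilon\neq0$,
$$r(x_1+\epsilon x_2)=r(x),\qquad r(x_1+\epsilon x_2')=-r(x).$$
Both arguments lie in $O$ and tend to $x_1$ as $\epsilon\to0$. This contradicts continuity. QED

## 3. An invariant separating the components of a fiber

**3.1.** From now on $y\in\mathfrak h$ is regular.

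**Proposition 3.1.** *The scheme $X_c$ is reduced and $F_c$ is dense in it.*

**Proof.** Every component of $X_c$ has dimension at least $\dim\mathfrak g-b=n$. By (C), if $x\in X_c\setminus F_c$, then $x+ty$ is singular for some $t$, and necessarily $t\in\Sigma_c$.

For each $t\in\Sigma_c$, the translate $X_c+ty$ is a fiber of $\Phi$. It meets only finitely many orbits, and by Theorem 2.1 it meets the singular ones in dimension less than $n$. So $F_c$ is dense. Thus $X_c$ is a generically smooth complete intersection, and hence reduced. QED

Since $F_c$ is smooth, its connected components correspond to the irreducible components of $X_c$. Each of them is stable under $T$.

**3.2.** For $x\in F_c$, regard $\varphi_x=x+ty$ as a section of $\mathfrak g\otimes\mathcal O(1)$ on $\mathbb P^1$, represented near $\infty$ by $y+x/t$. All its values are regular.

For $x,x'\in F_c$, let $\mathcal T(x,x')$ be the sheaf of holomorphic $G$-valued functions $g$ with $g\cdot\varphi_x=\varphi_{x'}$. By (A), the map $(g,z)\mapsto(z,g\cdot z)$ is a surjective submersion from $G\times\mathfrak g^{\rm reg}$ to $\mathfrak g^{\rm reg}\times_{\mathbb C^\ell}\mathfrak g^{\rm reg}$. So $\mathcal T(x,x')$ is a torsor under $\mathcal J=\mathcal T(x,x)$. The sheaf $\mathcal J$ is abelian, and therefore independent of $x\in F_c$ up to canonical isomorphism.

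Let $\mathfrak j$ be the vector bundle of centralizers of $\varphi_x$ in $\mathfrak g$. Regular centralizers in $G$ are connected, so there is an exact sequence of sheaves
$$0\to\mathcal L\to\mathfrak j\xrightarrow{\ \exp\ }\mathcal J\to1.\tag{3.1}$$
On $U=\mathbb P^1\setminus\Sigma_c$, the sheaf $\mathcal L$ is a local system with fiber $\Lambda$ at $\infty$ and monodromy group $W_c$. Since $\Sigma_c$ is finite, Poincaré duality gives
$$H^2(\mathbb P^1,\mathcal L)=H^2_{\rm cpt}(U,\mathcal L)=H_0(U,\mathcal L)=\Lambda_c .$$
Let $\kappa(x,x')\in\Lambda_c$ be the image of the class of $\mathcal T(x,x')$ under the connecting map of (3.1). Composition of torsors gives
$$\kappa(x,x'')=\kappa(x,x')+\kappa(x',x'').\tag{3.2}$$

One can compute $\kappa$ as a winding number. Choose $R$ so that $\Sigma_c$ lies in $|t|<R$, and put $D_+=\{|t|\le R\}$ and $D_-=\{|t|\ge R\}\cup\{\infty\}$. On an open disc one has $H^1(\mathfrak j)=0$, and also $H^2(\mathcal L)=0$ because $\mathcal L$ is constructible. So $\mathcal T(x,x')$ has sections $k$ and $g$ on neighborhoods of $D_+$ and $D_-$ respectively.

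On $D_-$ write $\varphi_x=h\cdot\lambda_c$, with $h$ holomorphic and $h(\infty)=1$. On the circle $|t|=R$ we obtain a loop
$$h^{-1}k^{-1}g\,h\quad\text{in } T,\tag{3.3}$$
which does not depend on $h$. By the Mayer–Vietoris sequence, $\kappa(x,x')$ is the image in $\Lambda_c$ of the class of this loop in $\pi_1(T)=\Lambda$, up to a universal sign. We normalize $\kappa$ so that the sign is $+$.

**Proposition 3.2.** *Let $x_0,x_0'\in F_{c_0}$. There is $\nu\in\Lambda$ such that $\kappa(x,x')$ is the image of $\nu$ in $\Lambda_c$ whenever $x,x'\in F_c$ are sufficiently close to $x_0,x_0'$.*

**Proof.** Choose $R,k,g$ for $(x_0,x_0')$, and let $\nu$ be the class of (3.3). For $c$ near $c_0$, the set $\Sigma_c$ still lies in $|t|<R$.

Near $D_+$ choose a holomorphic complement $\mathfrak m(t)$ to the centralizer of $\varphi_{x_0}(t)$, and consider the equation
$$k(t)\exp(u)\cdot\varphi_x(t)=\varphi_{x'}(t),\qquad u\in\mathfrak m(t).$$
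Both sides lie in the same fiber of the submersion $\chi|\mathfrak g^{\rm reg}$. At $(x,x',u)=(x_0,x_0',0)$, the derivative in $u$ is an isomorphism onto the tangent space of that fiber. By the implicit function theorem and compactness of $D_+$, there is a unique small solution $u$, holomorphic in $t$ and continuous in $(x,x')$.

The same argument applies to $g$ on $D_-$. So the loop (3.3) deforms continuously, and its class remains $\nu$. QED

**3.3.** We now show that $\kappa$ separates components.

**Theorem 3.3.** *Two points $x,x'\in F_c$ lie in the same connected component if and only if $\kappa(x,x')=0$.*

**Proof.** By Proposition 3.2, $\kappa(x,\cdot)$ is locally constant on $F_c$. This gives one direction.

Suppose $\kappa(x,x')=0$. By (3.1), there are local sections $g_i$ of $\mathcal T(x,x')$ and a cocycle $v_{ij}$ of $\mathfrak j$ with $g_i^{-1}g_j=\exp v_{ij}$. For $s\in\mathbb C$, the cocycles $\exp(sv_{ij})$ define a holomorphic family of $G$-bundles $P_s$ on $\mathbb P^1$. They centralize $\varphi_x$, so $\varphi_x$ defines an everywhere regular section $\psi_s$ of ${\rm ad}P_s\otimes\mathcal O(1)$ with invariants $c$. For $s=0$ and $s=1$, the pair $(P_s,\psi_s)$ is isomorphic to the trivial bundle with the section $\varphi_x$ and $\varphi_{x'}$ respectively.

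By Grothendieck's theorem [Gr], each $P_s$ is induced from a cocharacter of $T$. Since $G$ is adjoint, $P_s$ is trivial exactly when $H^0({\rm ad}P_s\otimes\mathcal O(-1))=0$. By semicontinuity, this holds on the complement $S$ of a closed discrete subset of $\mathbb C$. The set $S$ is connected and contains $0$ and $1$.

The trivial bundle on $\mathbb P^1$ is rigid, so the family can be trivialized locally on $S$. Then $\psi_s=x_s+ty_s$ with $\chi(y_s)=\chi(y)$, and we may adjust the trivialization so that $y_s=y$. Now $x_s\in F_c$ is locally holomorphic in $s$ and is well defined up to $G^y=T$. Its component is therefore independent of $s\in S$. QED

With $\sigma$ as in (D), define
$$\mu(x)=\rho^\vee+\kappa(\sigma(c),x)\in\Lambda_c\qquad(x\in F_c).\tag{3.4}$$
By (3.2) and Theorem 3.3, $\mu$ embeds the set of components of $F_c$ in $\Lambda_c$. It remains to find the image.

## 4. The components and the weights of highest weight $\rho^\vee$

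**4.1.** Choose $a\in\mathfrak h$ such that the numbers $t_\alpha=-\alpha(a)/\alpha(y)$, for $\alpha\in\Delta_+$, are distinct. In §§4.1–4.2 we put $c=\Phi(a)$ and $\lambda(t)=a+ty$. Then $\lambda_c=\lambda$, $W_c=1$ and $\Lambda_c=\Lambda$.

Let $B'\supset T$ be a Borel subgroup, with nilradical $\mathfrak n'$. For $x\in F_c$, fact (B) gives a morphism $f_x:\mathbb P^1\to G/B'$ defined by
$$f_x(t)=gB'\iff g^{-1}\cdot(x+ty)\in\lambda(t)+\mathfrak n'.$$
Let $d_{B'}(x)$ be its degree, an element of the coroot lattice. That is, for each $B'$-dominant weight $\varpi$, the number $\langle\varpi,d_{B'}(x)\rangle$ is the degree of the curve $f_x(t)\cdot[v_\varpi]$ in $\mathbb P(V_\varpi)$, where $v_\varpi$ is a highest weight vector. In particular, $d_{B'}(x)$ is a nonnegative integral combination of $B'$-positive coroots.

We claim that
$$\kappa(x,x')=d_{B'}(x)-d_{B'}(x').\tag{4.1}$$
Take $\varpi$ dominant and in the root lattice, and use the notation of (3.3). Let $v(t)$ be a nowhere zero holomorphic vector on $D_+$ spanning the line $f_x(t)\cdot[v_\varpi]$. On the circle, $v=\theta\,hv_\varpi$, where the scalar function $\theta$ has winding number $\langle\varpi,d_{B'}(x)\rangle$. For $x'$ we may use $kv$ on $D_+$ and $ghv_\varpi$ on $D_-$. Then
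$$kv=\theta\cdot\varpi(h^{-1}k^{-1}gh)^{-1}\cdot ghv_\varpi ,$$
and (4.1) follows by taking winding numbers.

**4.2.** We next construct points of $F_c$ near $a$ and compute their degrees. Choose root vectors with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. Let $\rho^\vee_{B'}$ be half the sum of the $B'$-positive coroots.

**Proposition 4.1.** *Let $E\subset\Delta$ contain exactly one root from each pair $\pm\alpha$. There is $x_E\in F_c$ such that for every $B'\supset T$,*
$$\rho^\vee_{B'}-d_{B'}(x_E)=\tfrac12\sum_{\beta\in E}\beta^\vee.\tag{4.2}$$

**Proof.** Let $z=\sum_{\alpha\in\Delta}z_\alpha e_\alpha$. By $T$-invariance and a computation in rank one,
$$I_j(\lambda(t)+z)-I_j(\lambda(t))=\sum_{\alpha\in\Delta_+}z_\alpha z_{-\alpha}\,\frac{\partial_{\alpha^\vee}I_j}{\alpha}(\lambda(t))+O(z^3).\tag{4.3}$$
The left side has degree at most $d_j-2$ in $t$. So the condition $a+z\in X_c$ consists of $\sum(d_j-1)=n$ equations.

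The $n$ coefficient vectors of the products $z_\alpha z_{-\alpha}$ are independent. Indeed, a relation among them with coefficients $c_\alpha$ gives, by (A),
$$\sum_{\alpha\in\Delta_+} c_\alpha\,\alpha^\vee/\alpha(\lambda(t))=0,$$
and the poles $t_\alpha$ are distinct. After a linear change, the equations therefore read $z_\alpha z_{-\alpha}+O(z^3)=0$.

For $\beta\in E$ substitute $z_\beta=s$ and $z_{-\beta}=sw_\beta$. After division by $s^2$, the equations become $w_\beta+O(s)=0$. The implicit function theorem gives a holomorphic curve
$$x(s)=a+s\sum_{\beta\in E}e_\beta+O(s^2)\quad\text{in } X_c .$$
We show that $x_E=x(s)$ works for small $s\ne0$.

For $\beta\in E$, let $D_\beta$ be a small closed disc about the zero of $\tau(t)=\frac12\beta(\lambda(t))$. Put $\mathfrak l=\mathfrak h+\mathbb Ce_\beta+\mathbb Ce_{-\beta}$. For $t\in D_\beta$, the operator ${\rm ad}\,\lambda(t)$ is invertible on $\mathfrak l^\perp$. So the implicit function theorem gives holomorphic $u\in\mathfrak l^\perp$ and $\xi\in\mathfrak l$ with
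$$x(s)+ty=\exp(u)\cdot\xi,\qquad u=O(s),\qquad\xi=\lambda(t)+se_\beta+O(s^2),$$
uniformly on $D_\beta$. For small $s\neq0$, the element $\xi$ is noncentral in $\mathfrak l$ and ${\rm ad}\,\xi$ is invertible on $\mathfrak l^\perp$. So $\xi$ is regular. The discs cover $\Sigma_c$, hence $x(s)\in F_c$ by (C).

Since $\chi(\xi)=c(t)$, the $\mathfrak l$-invariants of $\xi$ can take only finitely many values for fixed $t$. By continuity in $s$, they equal those of $\lambda(t)$. Thus the $\mathfrak{sl}_2$-component of $\xi$,
$$\begin{pmatrix}\tau+O(s^2)&s+O(s^2)\\O(s^2)&-\tau+O(s^2)\end{pmatrix},$$
has eigenvalues exactly $\tau$ and $-\tau$. It has corresponding nowhere zero eigenvectors
$$(1,\ O(s))\qquad\text{and}\qquad(s+O(s^2),\ -2\tau+O(s^2)).\tag{4.4}$$

The number $\langle\varpi,d_{B'}(x(s))\rangle$ counts the zeros of the highest weight coordinate along $f_{x(s)}$. Outside the discs, $f_{x(s)}$ tends uniformly to the base point as $s\to0$, so there are no zeros there.

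On $D_\beta$ put $N=|\langle\varpi,\beta^\vee\rangle|$. The vector $v_\varpi$ generates the $\mathfrak{sl}_2$-module $S^N\mathbb C^2$. The curve is represented by $\exp(u)$ applied to the $N$-th power of one of the vectors (4.4).

If $\beta$ is $B'$-positive, it is the first vector. The highest weight coordinate is then $1+O(s)$, which has no zeros. If $\beta$ is $B'$-negative, it is the second. The coordinate is then $(-2\tau)^N+O(s)$, which has $N$ zeros by Rouché's theorem.

So $d_{B'}(x_E)$ is the sum of $-\beta^\vee$ over the $B'$-negative roots $\beta\in E$. This is (4.2). QED

**Proposition 4.2.** *For $c=\Phi(a)$ one has $\mu(F_c)=\Psi$.*

**Proof.** Here $\sigma(c)=e+a$. For $B'=B$ the map $f_{e+a}$ is constant. So (3.4) and (4.1) give $\mu(x)=\rho^\vee-d_B(x)$, and Proposition 4.1 gives $\Psi\subset\mu(F_c)$.

By (4.2), the element $\rho^\vee_{B'}-d_{B'}(x)$ is independent of $B'$ when $x=x_E$. By (4.1), the same then holds for every $x\in F_c$. Hence, for every $B'$, the difference $\rho^\vee_{B'}-\mu(x)=d_{B'}(x)$ is a nonnegative integral combination of $B'$-positive coroots. This property characterizes the weights of the irreducible representation of highest weight $\rho^\vee$. So $\mu(x)\in\Psi$. QED

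**4.3. Proof of Theorem 0.3.** By Proposition 3.1 and Theorem 3.3, it remains to show that $\mu(F_c)$ is the image of $\Psi$ for every $c$. We compare each fiber with the zero fiber.

Define $\epsilon\cdot c$ by $\Phi(\epsilon x)=\epsilon\cdot\Phi(x)$. For $\epsilon\ne0$, the scaling $(x,t)\mapsto(\epsilon x,\epsilon t)$ identifies $F_c$, $W_c$ and $\kappa$ with the corresponding objects for $\epsilon\cdot c$. Also, $\epsilon\sigma(c)$ is $T$-conjugate to $\sigma(\epsilon\cdot c)$. Hence
$$\mu(\epsilon x)=\mu(x).\tag{4.5}$$

Choose points $x_1,\dots,x_r$, one in each component of $F_0$. Let $\sigma_i$ be a holomorphic section of $\Phi$ near $0$ with $\sigma_i(0)=x_i$. Since $W_0=1$, the set $\Psi_0=\{\mu(x_i)\}$ lies in $\Lambda$. Fix $c$. By Proposition 3.2, for small $\epsilon\neq0$ the element $\mu(\sigma_i(\epsilon\cdot c))$ is the image of $\mu(x_i)$ in $\Lambda_c$.

We claim that for small $\epsilon\neq0$, every component of $X_{\epsilon\cdot c}$ contains some $\sigma_i(\epsilon\cdot c)$. Let $Z$ be a component of $X_c$, and let $\mathcal Z$ be the closure of $\{(\epsilon x,\epsilon)\mid x\in Z,\ \epsilon\ne0\}$ in
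$$\mathcal X=\{(z,\epsilon)\in\mathfrak g\times\mathbb C\mid\Phi(z)=\epsilon\cdot c\}.$$
The variety $\mathcal Z$ is irreducible of dimension $n+1$, and its fiber over $\epsilon\ne0$ is $\epsilon Z$. Its fiber over $0$ contains the origin, so it is nonempty of dimension $n$. That fiber therefore contains a component of $X_0$, and hence some $x_i$.

Now $\mathcal X$ is smooth of dimension $n+1$ at $(x_i,0)$, so it coincides with $\mathcal Z$ near that point. Thus $\sigma_i(\epsilon\cdot c)\in\epsilon Z$ for small $\epsilon\neq0$, which proves the claim.

By the claim and (4.5), $\mu(F_c)$ is the image of $\Psi_0$ in $\Lambda_c$ for every $c$. Taking $c=\Phi(a)$, Proposition 4.2 gives $\Psi_0=\Psi$. Finally, $\mu(\sigma(c))=\rho^\vee$ by definition. QED

**4.4.** We record two consequences.

**Corollary 4.3.** *The fiber $F_c$ has at most $|\Psi|$ components, with equality if and only if $W_c=1$. It is connected if and only if $\sum_{w\in W_c}(1-w)\Lambda$ is the coroot lattice.*

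**Proof.** If $1\ne w\in W_c$, then $\rho^\vee$ and $w\rho^\vee$ are distinct elements of $\Psi$ with the same image. This gives the first statement. For the second, the differences of elements of $\Psi$ generate the coroot lattice, and this lattice contains every $(1-w)\Lambda$. QED

**Corollary 4.4.** *Let $\mathfrak g=\mathfrak{sl}_N$ and $x\in X_c$. Let $N_1,\dots,N_r$ be the degrees in $z$ of the irreducible factors of $\det(z-x-ty)$. Then the number of components of $F_c$ is*
$$\sum_{\mathcal F}\ \prod_{\{i,j\}\in\mathcal F}N_iN_j,$$
*where $\mathcal F$ runs over the forests on the vertex set $\{1,\dots,r\}$.*

**Proof.** The orbits of $W_c$ on $\{1,\dots,N\}$ have sizes $N_1,\dots,N_r$. The map $\Lambda\to\Lambda_c=\mathbb Z^r/\mathbb Z(N_1,\dots,N_r)$ adds the coordinates in each orbit. The set $\Psi$ consists of the outdegree vectors of orientations of the complete graph on $N$ vertices.

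These vectors all have the same coordinate sum. So the image of $\Psi$ is in bijection with the outdegree vectors of orientations of the multigraph with $N_iN_j$ edges between $i$ and $j$. By a theorem of Stanley (see [KW]), the number of outdegree vectors of a multigraph equals its number of spanning forests. QED

For example, the zero fiber has $2,7,38,291$ components for $N=2,3,4,5$.
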